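\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\e{\epsilon}
\def\db{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Structurally Stable Contactomorphisms Are $C^0$-Dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the dynamics of contactomorphisms of a closed cooriented contact manifold $(M,\xi)$ of any dimension.

We show that $(M,\xi)$ carries Morse--Smale contact vector fields whose trajectories all have arbitrarily small diameter.

With their help, we prove the contact version of the isotopy and density theorems of Smale, Shub, and Shub--Sullivan: every contactomorphism can be deformed, by an arbitrarily $C^0$-small contact isotopy, into one that satisfies Axiom A and strong transversality and has a zero-dimensional non-wandering set. In particular, structurally stable contactomorphisms are $C^0$-dense in every contact isotopy class.

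As applications, contactomorphisms with convex suspensions are $C^0$-dense among the coorientation-preserving ones, and a generic contact homeomorphism has the shadowing property.
\end{abstract}

\maketitle

\section{Introduction}

Smale \cite{Sm} proved that every diffeomorphism of a closed manifold is isotopic to a structurally stable one. Shub \cite{Sh} and Shub--Sullivan \cite{SS} showed that the isotopy can be made $C^0$-small. The resulting maps are {\sf Smale diffeomorphisms}: they satisfy Axiom A and strong transversality, and their non-wandering sets are totally disconnected. This paper answers the following question affirmatively:
\smallskip

\emph{``Do these theorems remain true within the group of contactomorphisms of a closed contact manifold?''}
\smallskip

Chaidez \cite{Ch} recently brought the Shub--Sullivan theorem into contact topology. He constructed $C^1$-open sets of topologically mixing contactomorphisms and used them to produce hypersurfaces that cannot be $C^2$-approximated by convex ones. Then, guided by \cite{SS}, he conjectured that hypersurfaces with Smale characteristic foliations are convex and $C^1$-dense. Our question is the discrete-time counterpart of this conjecture. To our knowledge, the density was not known for any closed contact manifold of dimension at least three. For other contactomorphisms that are far from being Smale, see the minimal examples of Hern\'andez-Corbato and Presas \cite{HP}.
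\smallskip

The classical argument composes the given map with a long-time flow of a Morse--Smale vector field whose trajectories are \emph{short}. In the smooth category, any fine triangulation supplies such a field. In the contact category, even the existence of one gradient-like field, the {\sf convexity} of Eliashberg and Gromov \cite{EG}, is a deep fact. It is due to Giroux \cite{G1} in dimension three. In higher dimensions, it follows from the open books of Giroux and Mohsen \cite{G2} (see \cite{CM}, \cite{Sa}, and \cite{BCHH} for another approach). These existence theorems do not bound the size of trajectories. The closest results that do control size are the contact cell decompositions in dimension three \cite{G2} and the plugs of \cite{BCHH}, \cite{EP}, which shorten the leaves of a characteristic foliation by folding the hypersurface.
\smallskip

The rest of the paper has four sections.
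\smallskip

{\sf In Section 2}, we collect the definitions and prove a transversality lemma for contact vector fields.
\smallskip

{\sf In Section 3}, we construct Morse--Smale contact flows with arbitrarily short trajectories (Theorem \ref{th.short}). As Giroux and Mohsen do, we start from the approximately holomorphic functions of Ibort, Mart\'inez-Torres, and Presas \cite{IMP}. We perturb the modulus of such a function to build a fine system of ``walls'', and then tilt the contact structure to make the perturbed function exactly holomorphic away from its zeros. Each crossing of a wall raises a bounded Lyapunov function by a definite amount, so no trajectory travels far.
\smallskip

{\sf In Section 4}, we prove our main result, the Contact Density Theorem \ref{th.main}: \emph{every contactomorphism of a closed cooriented contact manifold is connected to a Smale contactomorphism by an arbitrarily $C^0$-small contact isotopy.}
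\smallskip

{\sf In Section 5}, we apply it to convex suspensions and to generic contact homeomorphisms.
\smallskip

Two limits of these results should be stated. First, the mixing examples from \cite{Ch} show that ``$C^0$'' cannot be replaced with ``$C^1$'' in Theorem \ref{th.main}. Second, our perturbations change the conformal factor by a large amount, so they do not yield $C^1$-small perturbations of the suspension. Thus we do not decide the conjecture from \cite{Ch} about hypersurfaces.

\section{Basics: contact vector fields, Morse--Smale flows, and Smale diffeomorphisms}

Throughout, $M$ is a closed manifold of dimension $2n+1\geq 3$, $\xi$ is a cooriented contact structure on $M$, and all maps are smooth unless stated otherwise.

Let $\beta$ be a contact form with the Reeb field $R$. A function $h$ on $M$ is the {\sf Hamiltonian} of a unique contact vector field $X=X_h$, defined by
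\begin{equation}\label{eq.ham}
\beta(X)=h,\qquad \iota_X d\beta=\mu\,\beta-dh,\qquad\text{where }\ \mu:=dh(R).
\end{equation}
It satisfies
\begin{equation}\label{eq.mu}
\mathcal L_X\beta=\mu\,\beta,\qquad X(h)=\mu\, h.
\end{equation}
Every tangent vector is the value of some contact vector field.

\begin{definition}\label{def.MS}
In this paper, a vector field is called {\sf Morse--Smale} if:
\begin{itemize}
\item it has finitely many zeros, all of them hyperbolic,
\item every trajectory tends to a zero in each direction of time,
\item for any two zeros $p,q$, the unstable manifold $W^u(p)$ is transversal to the stable manifold $W^s(q)$. \hfill $\diamondsuit$
\end{itemize}
\end{definition}

\begin{definition}\label{def.Smale}
A diffeomorphism $f$ satisfies {\sf Axiom A} if its non-wandering set $\Omega(f)$ is hyperbolic and the periodic points are dense in $\Omega(f)$. It satisfies {\sf strong transversality} if, in addition, the stable and unstable manifolds of any two points of $\Omega(f)$ are transversal. If, moreover, $\Omega(f)$ is totally disconnected, then $f$ is a {\sf Smale diffeomorphism}. \hfill $\diamondsuit$
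\end{definition}

By Robbin's theorem \cite{R}, Axiom A and strong transversality imply {\sf structural stability}: every diffeomorphism that is $C^1$-close to $f$ is topologically conjugate to $f$. We will check these two conditions with the following criterion.

\begin{theorem}[Ma\~n\'e \cite{M}]\label{th.Mane}
For a diffeomorphism $f$ of a closed manifold $M$, put
$$B^\pm(x):=\big\{v\in T_xM:\ \liminf_{j\to\pm\infty}|Df^j(v)|=0\big\}.$$
Then $f$ satisfies Axiom A and strong transversality if and only if $B^+(x)+B^-(x)=T_xM$ for all $x\in M$. \hfill $\diamondsuit$
\end{theorem}

By (\ref{eq.mu}), the locus $\{h=0\}$ is invariant under the flow of $X_h$, and no contact perturbation destroys this feature. So the usual Kupka--Smale argument needs an extra hypothesis.

\begin{lemma}\label{lem.KS}
Let $X$ be a contact vector field with finitely many zeros, all hyperbolic and with $\mu\neq0$. Let $V$ be a union of neighborhoods of the zeros with disjoint closures, and let $\mathcal K$ be the Fr\'echet space of smooth functions that vanish on $V$. Let $\mathcal K_0\subset\mathcal K$ be an open set such that, for $K\in\mathcal K_0$, the field $X+X_K$ has the same zeros as $X$ and has no non-constant trajectory from a zero $p$ to a zero $q$ with $p=q$ or with $\mu(p)<0<\mu(q)$.

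Then, for a dense set of $K\in\mathcal K_0$, all the stable and unstable manifolds of $X+X_K$ are transversal.
\end{lemma}

\begin{proof}
Let $\phi^K_t$ be the flow of $X+X_K$. Small local invariant manifolds $W^u_{loc}(p)$, $W^s_{loc}(q)$ lie in $V$ and do not depend on $K$. Fix zeros $p\neq q$ and an integer $T>0$. We claim that the map
$$\mathcal K_0\times W^u_{loc}(p)\to M,\qquad (K,x)\mapsto\phi^K_T(x),$$
is transversal to $W^s_{loc}(q)$.

Suppose that this fails at $(K,x)$. Rename $X+X_K$ as $X$, and let $h$ be its Hamiltonian. By the first variation formula, there is a non-zero flow-invariant covector field $\zeta$ along the trajectory $\gamma$ of $x$ which annihilates $TW^u(p)$ and $TW^s(q)$ and satisfies $\int_0^T\zeta(X_{K'})\,dt=0$ for all $K'\in\mathcal K$. Write $\zeta=A\beta+\iota_Wd\beta$ with $W\in\ker\beta$. By (\ref{eq.ham}),
$$\int_0^T\big(AK'+dK'(W)\big)\,dt=0\quad\text{for all }K'\in\mathcal K.$$
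Consider a short arc of $\gamma([0,T])$ outside of $\bar V$, and functions $K'$ supported near it. Those that vanish on the arc show that $W=bX$ there, for some function $b(t)$. Integration by parts then gives $A=\dot b$.

By (\ref{eq.mu}), either $h$ has no zeros on $\gamma$, or it vanishes on $\gamma$. In the first case, $0=\beta(W)=bh$ forces $\zeta=0$, which is excluded. Hence $h=0$ on $\gamma$, and on our arc
$$\zeta=(\dot b+\mu b)\,\beta-b\,dh.$$
Along $\gamma$, the forms $\beta$ and $dh$ are independent, since $X\neq0$, and $\mathcal L_X$ multiplies each of them by $\mu$. So the invariance of $\zeta$ gives $\dot b+\mu b=0$. Thus $\zeta$ is a multiple of $dh$ on the arc, and by invariance along all of $\gamma$.

Letting $t\to\mp\infty$, we see that $dh_p$ annihilates the unstable subspace at $p$, and $dh_q$ annihilates the stable subspace at $q$. By (\ref{eq.mu}), the non-zero covector $dh_p$ is an eigen-covector of the linearization of $X$ at $p$, with the eigenvalue $\mu(p)$. If $\mu(p)$ were positive, $dh_p$ would annihilate the stable subspace as well. So $\mu(p)<0$. Similarly, $\mu(q)>0$. This contradicts the hypothesis and proves the claim.

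Fix compact disks around $p$ and $q$ in the two local manifolds. The set of $K$ for which the $\phi_T^K$-image of the first disk is transversal to the second one is open. By compactness, near a given $K$, finitely many directions in $\mathcal K$ suffice for the claim. So this set is also dense, by the parametric transversality theorem. It remains to intersect these sets over all $p,q,T$ and to apply Baire's theorem.
\end{proof}

\section{On contact flows with short trajectories}

Fix a contact form $\alpha$ for $\xi$ and a $d\alpha$-compatible complex structure $J$ on $\xi$. Let $g_1$ be the metric that equals $d\alpha(\cdot,J\cdot)$ on $\xi$ and makes the Reeb field of $\alpha$ a unit normal to $\xi$. In the statements of our main theorems, distances are measured in $g_1$. For a complex function $s$ and $v\in\xi$, put
$$\db s(v):=\tfrac12\big(ds(v)+i\,ds(Jv)\big).$$

We use the main theorem of \cite{IMP}, applied to the trivial line bundle with the connection $\nabla=d-ik\alpha$. It is restated in \cite{P}, Section 2, and in \cite{G2}, Section C.

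\begin{theorem}[Ibort, Mart\'inez-Torres, Presas]\label{th.IMP}
There exist constants $C,\eta>0$ and, for all large integers $k$, functions $s_k:M\to\C$ such that, in the norms of the metric $kg_1$,
$$|s_k|+|\nabla s_k|+|\nabla^2s_k|\leq C,\qquad |\db s_k|+|\nabla\db s_k|\leq Ck^{-1/2},$$
and $\big|ds_k|_\xi\big|\geq8\eta$ at the points where $|s_k|\leq8\eta$. \hfill $\diamondsuit$
\end{theorem}

Multiplying by a constant, we may assume that $|s_k|\leq1/2$. We write $s:=s_k$ and always take $k$ to be large. Below, $c$ and $C$ denote positive constants that depend only on $(M,\alpha,J)$ and on the constants in Theorem \ref{th.IMP}. They depend neither on $k$ nor on the small parameter $\delta$ that will appear in Lemma \ref{lem.walls}.
\smallskip

Put $\beta:=k\alpha$, and let $R$ be the Reeb field of $\beta$. Let $G$ be the metric that equals $kg_1$ on $\xi$ and makes $R$ a unit normal to $\xi$. Then
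\begin{equation}\label{eq.G}
G\geq kg_1.
\end{equation}
\emph{In the rest of this section, the norms of vectors and forms are taken in $G$.}

Cover $M$ by finitely many compact sets, near each of which $\xi$ has a $g_1$-orthonormal frame $e_1,\dots,e_{2n}$. Then $E_0:=R$ and $E_i:=k^{-1/2}e_i$ form a $G$-orthonormal frame. The coefficients of the brackets $[E_i,E_j]$ and of $J$ in this frame, together with their derivatives along the frame, are bounded independently of $k$. In particular, the curvature of $G$ is uniformly bounded.

For a function $\psi$, we denote by $\|\psi\|_r$ the maximum of the absolute values of its derivatives of orders $\leq r$ along these frames. For a $1$-form $a$, we apply this to its components. Note that $|da|\leq C\|a\|_1$. Since $E_is=\nabla_{E_i}s$ for $i\geq1$, while $Rs=is+\nabla_Rs$ and $R$ has length $k^{-1/2}$ in $kg_1$, Theorem \ref{th.IMP} gives
\begin{equation}\label{eq.s}
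\|s\|_2\leq C,\qquad |Rs-is|\leq Ck^{-1/2},\qquad \|\db s\|_1\leq Ck^{-1/2}.
\end{equation}

We denote by $B(r)$ the open ball of radius $r$ in $\R^{2n+1}$, with coordinates $y=(y_1,\dots,y_{2n},z)$.

\begin{lemma}\label{lem.charts}
There are constants $\Lambda$ and $\nu$, independent of $k$, and finitely many charts $\kappa_j:B(4)\to M$ such that:
\begin{itemize}
\item in each chart, $R=\partial_z$, and the matrix of the frame $\{E_i\}$, its inverse, and their first derivatives are bounded by $C$,
\item each $\kappa_j$ changes the lengths of vectors by a factor between $1/\Lambda$ and $\Lambda$,
\item the sets $\kappa_j(B(1))$ cover $M$,
\item the charts are painted in $\nu$ colors so that charts of the same color have disjoint images.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a finite atlas in which $\alpha=dz+\sum_{i=1}^n y_i\,dy_{n+i}$. Given $x\in M$, pick a chart of the atlas that contains a ball of a fixed radius around $x$. Move $x$ to the origin by a translation of the Heisenberg group, which preserves this form. Then multiply the coordinates $y_i$ by $k^{1/2}$ and $z$ by $k$. In the new coordinates, $\beta=dz+\sum y_i\,dy_{n+i}$. The fields $E_1,\dots,E_{2n}$ are related to the standard frame of its kernel by a matrix which is bounded, together with its inverse and derivatives. So we get a chart $\kappa_x$, centered at $x$, with the first two properties.

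The set $\kappa_x(B(1))$ contains the open $G$-ball of radius $1/\Lambda$ around $x$, and $\kappa_x(B(4))$ lies in the ball of radius $4\Lambda$. Take for the centers a maximal $(1/\Lambda)$-separated set. By the curvature bound and the Bishop--Gromov inequality, each chart meets fewer than $\nu$ others, with $\nu$ independent of $k$. Hence $\nu$ colors suffice.
\end{proof}

On the set $\{|s|\geq\eta\}$, write $s=e^{-u+i\theta}$. By (\ref{eq.s}), there we have $\|u\|_2+\|d\theta\|_1\leq C$ and $R\theta\geq1/2$. For a real function $w$ on this set, put
$$Dw:=\Big(dw-\frac{Rw}{R\theta}\,d\theta\Big)\Big|_\xi.$$
This is the differential of $w$ along the hypersurfaces $\{\theta=const\}$, transferred to $\xi$ along $R$. The operator $D$ is linear, $|Dw|\leq C\|w\|_1$, and $\|Dw\|_1\leq C\|w\|_2$.

The next lemma builds the walls. Its proof uses the coloring scheme of Donaldson \cite{D}. Our perturbations need not be holomorphic, so they can have disjoint supports.

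\begin{lemma}\label{lem.walls}
For each $\delta\in(0,1/2)$, there is $\rho\in(0,1)$, independent of $k$, with the following property. For all large $k$, there exist a function $\psi:M\to\R$ with $\|\psi\|_2\leq\delta$ and numbers $t_j\in[1,2]$ such that:
\begin{itemize}
\item at each point of each {\sf wall} $\mathcal W_j:=\kappa_j(\{t_j\leq|y|\leq t_j+\rho\})$ where $|s|\geq4\eta$ and $|\Im s|\leq\rho$, we have $|D(u+\psi)|\geq\rho$,
\item the restriction of $u+\psi$ to the hypersurface $\{\Im s=0,\ |s|>\eta\}$ is a Morse function.
\end{itemize}
\end{lemma}

\begin{proof}
We first work in one chart $\kappa_j$. Let $\psi'$ be any function with $\|\psi'\|_2\leq1$. Where $|s|\geq\eta$, write $D(u+\psi')=\sum_{i=1}^{2n}b_i\,dy_i|_\xi$. The map $b=(b_1,\dots,b_{2n})$ has its derivative bounded by $C$. For a small $r>0$, put
$$Z_r:=\{y\in B(3):\ |s|\geq4\eta,\ |\Im s|\leq r\}.$$
By (\ref{eq.s}), $\partial_z\Im s=\Re s+O(k^{-1/2})$. So, within a distance $c$ from $Z_r$, we have $|s|\geq\eta$ and $|\partial_z\Im s|\geq\eta$. On the $r$-neighborhood of $Z_r$, $|\Im s|\leq Cr$. Hence each vertical line meets this neighborhood in a set of length $\leq Cr$, and the volume of the neighborhood is at most $Cr$. It follows that $Z_r$ is covered by $Cr^{-2n}$ balls of radius $r$ with centers in $Z_r$.

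Call a pair $(\ell,t)\in\R^{2n}\times[1,2]$ {\sf bad} if, for some $y\in Z_r$,
$$|b(y)+\ell|\leq r\quad\text{and}\quad\big||y|-t\big|\leq r.$$
Each ball of the cover accounts for a set of bad pairs of measure $\leq Cr^{2n+1}$. So all the bad pairs have measure $\leq Cr$. Therefore, given $\sigma>0$, there is $r=r(\sigma)>0$, independent of $k$, $j$, and $\psi'$, such that some pair $(\ell,t_j)$ with $|\ell|\leq\sigma$ is not bad.

Put $\psi_j:=\lambda(y)\sum_i\ell_iy_i$, where $\lambda$ is a fixed cut-off function, equal to $1$ on $B(3)$ and supported in $B(4)$. Then $\|\psi_j\|_2\leq C\sigma$. Since $Ry_i=0$, we have $D\psi_j=\sum_i\ell_i\,dy_i|_\xi$ on $B(3)$. Thus
\begin{equation}\label{eq.wall}
|D(u+\psi'+\psi_j)|\geq c\,r(\sigma)\quad\text{on }\ Z_r\cap\{t_j\leq|y|\leq t_j+r\}.
\end{equation}

Now treat the colors one by one. At the $m$-th step, apply this construction simultaneously in all the charts of color $m$, with $\sigma=\sigma_m$ and with $\psi'$ equal to the sum of the previous perturbations. Choose $\sigma_1,\dots,\sigma_\nu$ successively so small that the total perturbation $\psi$ has $\|\psi\|_2\leq\delta/2$, and that all the steps after the $m$-th one change $D(u+\psi)$ by less than $c\,r(\sigma_m)/2$. These choices do not depend on $k$. Half of each bound (\ref{eq.wall}) survives, which gives the first property with some $\rho$ independent of $k$.

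By Sard's theorem, a further arbitrarily small perturbation of $\psi$ gives the second property. The first one persists after we halve $\rho$.
\end{proof}

From now on, $\delta$ is small, $k\geq\delta^{-2}$, and
$$S:=e^{-\psi}s=F+iH,$$
with real $F$ and $H$. Then $|s|/2\leq|S|\leq1$, and (\ref{eq.s}) gives
\begin{equation}\label{eq.S}
\|S\|_2\leq C,\qquad|RS-iS|\leq C\delta,\qquad\|\db S\|_1\leq C\delta.
\end{equation}
Moreover, $\big|dS|_\xi\big|\geq4\eta$ where $|s|\leq8\eta$.

The error $\db S$ may be much larger than the gain $\rho$ from Lemma \ref{lem.walls}. We remove it by tilting the contact hyperplanes, using that $RS\neq0$ away from the zeros of $S$.

\begin{lemma}\label{lem.tilt}
For a small $\delta$, there exist a contact form $\beta'$, with the kernel $\xi'$ and the Reeb field $R'$, and a complex structure $J'$ on $\xi'$ such that:
\begin{enumerate}
\item $|\beta'-\beta|+|d\beta'-d\beta|+|R'-R|\leq C\delta$ and $|R'S-iS|\leq C\delta$,
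\item $|J'v|\leq(1+C\delta)|v|$ and $d\beta'(v,J'v)\geq|v|^2/2$ for all $v\in\xi'$,
\item where $|s|\geq2\eta$, we have $dF=dH\circ J'$ on $\xi'$,
\item where $|s|\leq8\eta$, we have $|dF-dH\circ J'|\leq C\delta$ and $|dH|\geq\eta$ on $\xi'$,
\item some diffeomorphism $\Psi$ takes the cooriented structure $\xi$ to $\xi'$ and moves each point by a $G$-distance at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a fixed smooth function of $|s|$ with values in $[0,1]$, equal to $0$ for $|s|\leq\eta$ and to $1$ for $|s|\geq2\eta$. On its support, $|RS|\geq\eta/4$. Define a real $1$-form $a$ by
$$a(R)=0,\qquad a|_\xi=-2\chi\,\Re\big(\db S/RS\big).$$
By (\ref{eq.S}), $\|a\|_1\leq C\delta$. Since $\db S(Jv)=-i\,\db S(v)$, for $v\in\xi$ we get
$$\tfrac12\big(a(v)+i\,a(Jv)\big)=-\chi\,\db S(v)/RS.$$

Put $\beta':=\beta-a$. Its kernel consists of the vectors $v':=v+a(v)R$, where $v\in\xi$. Define $J'v':=(Jv)'$. As $|a|+|da|\leq C\delta$, all the forms $\beta_t:=\beta-ta$, $t\in[0,1]$, are contact, and (1) and (2) hold. By the previous formula,
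$$\tfrac12\big(dS(v')+i\,dS(J'v')\big)=(1-\chi)\,\db S(v).$$
The real part of this identity gives (3) and the first inequality in (4). Together with the bound $\big|dS|_\xi\big|\geq4\eta$, that inequality gives the second one.

Finally, by Gray's theorem (\cite{Ge}, Section 2.2), $\xi$ is carried to $\xi'$ by the flow of the field $V_t\in\ker\beta_t$ such that $\iota_{V_t}d\beta_t=a$ on $\ker\beta_t$. Since $|V_t|\leq C\delta\leq1$, this proves (5).
\end{proof}

\begin{theorem}[Short trajectories]\label{th.short}
For every $\e>0$, there exists a contact vector field $X$ on $(M,\xi)$ such that:
\begin{itemize}
\item $X$ is Morse--Smale,
\item every trajectory of $X$ has diameter less than $\e$,
\item for some contact vector field $Y$, we have $\alpha([X,Y])>0$ everywhere.
\end{itemize}
\end{theorem}

\begin{proof}
We work with $\xi'$ and return to $\xi$ in the last of four steps. The number $\delta$ is fixed so small that the inequalities below hold; this choice does not depend on $k$.
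\smallskip

{\bf (1)} \emph{A Lyapunov function.} Let $X$ be the contact field with the Hamiltonian $-H$ with respect to $\beta'$. Thus
$$X=-HR'+Z,\qquad Z\in\xi',\qquad \iota_Zd\beta'=dH\ \text{ on }\xi'.$$
Up to uniform factors, $|Z|$ is comparable to $\big|dH|_{\xi'}\big|$, and $|X|$ to $|H|+|Z|$. By Lemma \ref{lem.tilt}(1),
$$R'F=-H+O(\delta),\qquad \mu=-R'H=-F+O(\delta).$$
Where $|s|\geq2\eta$, Lemma \ref{lem.tilt} gives
$$dF(Z)=dH(J'Z)=d\beta'(Z,J'Z)\geq|Z|^2/2.$$
Where $|s|\leq8\eta$, the same holds up to an error $C\delta|Z|$, and there $|Z|\geq c$. So $dF(Z)\geq|Z|^2/4$ everywhere, and
\begin{equation}\label{eq.XF}
X(F)\geq H^2+\tfrac14|Z|^2-C\delta|H|.
\end{equation}

To absorb the last term, consider the Lipschitz function
$$L:=F\,\big(1-\tfrac12|H|\big),\qquad|L|\leq1.$$
By (\ref{eq.mu}), $|H|$ is smooth along each trajectory, and $X(|H|)=\mu|H|$. Therefore
$$X(L)\geq\tfrac12H^2+\tfrac18|Z|^2+|H|\big(\tfrac12F^2-C\delta\big).$$
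At each point, one of the following holds: $|Z|\geq c$, or $F^2\geq8\eta^2$, or $H^2\geq8\eta^2$. Indeed, where $|s|\geq8\eta$, we have $|S|\geq4\eta$. In each of the three cases, the term $C\delta|H|$ is at most half of one of the positive terms. Thus
\begin{equation}\label{eq.L}
X(L)\geq c\,|X|^2.
\end{equation}

Let $Y$ be the contact field with the Hamiltonian $F$. By (\ref{eq.XF}) and the same three cases,
\begin{equation}\label{eq.bracket}
\beta'([X,Y])=X(F)-\mu F\geq|S|^2+\tfrac14|Z|^2-C\delta>0.
\end{equation}
\smallskip

{\bf (2)} \emph{The zeros are hyperbolic.} At a zero $p$ of $X$, we have $H=0$ and $Z=0$. So $|s(p)|>8\eta$ and, by (\ref{eq.bracket}),
\begin{equation}\label{eq.sign}
\mu(p)L(p)=\mu(p)F(p)<0.
\end{equation}
Near $p$, the set $\Sigma:=\{H=0\}=\{\Im s=0\}$ is an invariant hypersurface with $T_p\Sigma=\xi'_p$. By (\ref{eq.mu}), the eigenvalue of $X$ in the direction normal to $\Sigma$ is $\mu(p)\neq0$.

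On $\Sigma$, we have $X=Z$. Write a unit tangent vector to $\Sigma$ as $v+bR'$, where $v\in\xi'$. Then $b\,R'H=-dH(v)$, so $b=O(|Z|)$. Also $dF(v)=dH(J'v)=O(|Z|)$. Hence $|d(F|_\Sigma)|\leq C|Z|$ near $p$. In particular, $p$ is a critical point of $F|_\Sigma=\pm e^{-(u+\psi)}$, and by Lemma \ref{lem.walls} it is non-degenerate. So, on $\Sigma$, the function $Z(F)\geq|Z|^2/2$ is bounded below by a positive multiple of the squared distance to $p$.

Comparing the quadratic terms, we see that the Hessian quadratic form of $F|_\Sigma$ strictly increases along every non-zero trajectory of the linearization of $Z$ on $T_p\Sigma$. Such a linear field has no eigenvalues on the imaginary axis. Thus $p$ is hyperbolic, and the zeros of $X$ are finite in number.
\smallskip

{\bf (3)} \emph{The speed on the walls.} We claim that
\begin{equation}\label{eq.speed}
|X|\geq c\rho\quad\text{on every wall }\mathcal W_j.
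\end{equation}
If $|s|\leq8\eta$, then $|Z|\geq c$. If $|\Im s|\geq\rho$, then $|H|\geq\rho/2$. At the remaining points of the wall, $|Dw|\geq\rho$ for $w:=u+\psi$. The form $dw-(Rw/R\theta)\,d\theta$ vanishes on $R$, so its norms on $\xi$ and on $\xi'$ are comparable. Since $-dw+i\,d\theta=dS/S$, Lemma \ref{lem.tilt}(3) yields
$$\rho\leq|Dw|\leq C\big|dS|_{\xi'}\big|\leq C|Z|.$$
This proves (\ref{eq.speed}).
\smallskip

{\bf (4)} \emph{Conclusion.} Let $V$ be a union of small neighborhoods of the zeros, and let $K$ be a sufficiently $C^2$-small function that vanishes on $V$. Outside of $V$, $|X|$ has a positive lower bound. So the field $X+X_K$ has the same zeros as $X$ and still satisfies (\ref{eq.bracket}) and (\ref{eq.speed}), with $c$ halved. Since $L$ is Lipschitz, it also satisfies (\ref{eq.L}), with $c$ halved, almost everywhere along each trajectory.

In particular, $L$ strictly increases along the non-constant trajectories. So each of them runs from a zero $p$ to a zero $q$ with $L(p)<L(q)$. By (\ref{eq.sign}), this rules out $\mu(p)<0<\mu(q)$. By Lemma \ref{lem.KS}, we can choose $K$ so that $X+X_K$ is Morse--Smale. We denote this field by $X$ again.

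By (\ref{eq.L}), $\int_\R|X|^2\,dt\leq C$ along every trajectory. Consider an arc of a trajectory whose ends are at the $G$-distance $9\Lambda$. It starts in some $\kappa_j(B(1))$ and must leave $\kappa_j(B(4))$, so it crosses the wall $\mathcal W_j$. The crossing has length at least $\rho/\Lambda$. By (\ref{eq.speed}), it contributes at least $c\rho^2$ to the integral. So a trajectory contains at most $C\rho^{-2}$ consecutive arcs of this kind, and its $G$-diameter is at most $C\rho^{-2}$.

Pull $X$ and $Y$ back by the diffeomorphism $\Psi$ from Lemma \ref{lem.tilt}. We get contact fields for $\xi$, and the $G$-diameters of trajectories grow by at most $2$. By (\ref{eq.G}), their $g_1$-diameters are at most
$$(C\rho^{-2}+2)\,k^{-1/2}.$$
As $\rho$ does not depend on $k$, this is less than $\e$ for large $k$.
\end{proof}

\section{The Contact Density Theorem}

The next theorem involves no contact geometry. It is a form of the construction from \cite{Sm}, \cite{Sh}, \cite{SS} that uses only the given flow and no auxiliary isotopies of handles. We prove it by a compactness argument of the type introduced by Sacker and Sell \cite{SaS} and Ma\~n\'e \cite{M}.

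\begin{theorem}\label{th.fit}
Let $\phi$ be the time-one map of a Morse--Smale vector field on $M$. Let $f$ be a diffeomorphism such that $f(W^u(p))$ is transversal to $W^s(q)$ for all zeros $p,q$. Then $f_N:=\phi^N\circ f$ is a Smale diffeomorphism for all large integers $N$.
\end{theorem}

\begin{proof}
A {\sf word} is a sequence $w=(w_j)_{j\in\Z}$ in the two letters $f$ and $\phi$. An {\sf orbit} of $w$ is a sequence of points with $x_{j+1}=w_j(x_j)$. Along it, the differentials transport vectors and covectors:
$$v_{j+1}=Dw_j(v_j),\qquad\zeta_j=\zeta_{j+1}\circ Dw_j.$$
The number $\zeta_j(v_j)$ does not depend on $j$. Let $A\geq1$ bound the norms of the differentials of $f^{\pm1}$ and $\phi^{\pm1}$.

Let $\mathcal S_m$ be the set of words in which any two letters $f$ are separated by at least $m$ letters $\phi$. These sets are compact and shift-invariant. Their intersection $\mathcal S_\infty$ is the countable set of words with at most one letter $f$. The proof takes three steps.
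\smallskip

{\bf (1)} \emph{A uniform estimate.} An orbit of a word from $\mathcal S_\infty$ tends to a zero of the field in each direction of time. By the two transversality assumptions, $T_{x_0}M$ is spanned by the vectors that tend to $0$ as $j\to+\infty$ and those that tend to $0$ as $j\to-\infty$. A bounded covector orbit annihilates all these vectors. So \emph{for the words from $\mathcal S_\infty$, every bounded covector orbit is zero}.

It follows that, for some $m$, all the covector orbits of all the words from $\mathcal S_m$ satisfy
\begin{equation}\label{eq.double}
\max_{|i|\leq m}|\zeta_{j+i}|\geq2|\zeta_j|\quad\text{for all }j.
\end{equation}
Otherwise, for each $m$, we would find a word from $\mathcal S_m$ and a covector orbit with $|\zeta_0|=1$ and $|\zeta_i|\leq2$ for $|i|\leq m$. A limit would be a bounded non-zero covector orbit of a word from $\mathcal S_\infty$.

Put $\lambda:=2^{-1/m}$ and $C_0:=A^m$. Then, for the words from $\mathcal S_m$,
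\begin{equation}\label{eq.convex}
|\zeta_j|\leq C_0\big(\lambda^{j-a}|\zeta_a|+\lambda^{b-j}|\zeta_b|\big)\quad\text{whenever }a\leq j\leq b.
\end{equation}
Indeed, let $\zeta\neq0$. Starting from $j$, use (\ref{eq.double}) to jump repeatedly, by at most $m$, to an index where the norm is at least twice as large. We eventually leave the interval $(a,b)$. If we first leave it on the left, we have made at least $(j-a)/m$ jumps and have landed within $m$ of $a$. So $|\zeta_j|\leq\lambda^{j-a}A^m|\zeta_a|$. The other case is symmetric.

Let $S^+,S^-\subset T^\ast_{x_0}M$ be the spaces of covectors whose orbits are bounded for $j\geq0$ and for $j\leq0$, respectively. Letting $b\to\infty$ in (\ref{eq.convex}), we get
\begin{equation}\label{eq.decay}
|\sigma_j|\leq C_0\lambda^{j-a}|\sigma_a|\quad\text{for }\sigma_0\in S^+,\ j\geq a,
\end{equation}
and there is a symmetric estimate for $S^-$. Also, $S^+\cap S^-=0$ by (\ref{eq.double}).
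\smallskip

{\bf (2)} \emph{Axiom A and strong transversality.} Consider an orbit of a word from $\mathcal S_m$. We claim that $v_b\to0$ as $b\to+\infty$, provided that $v_0$ annihilates $S^+$.

Choose a complement $P$ of $S^+$ in $T^\ast_{x_0}M$. By compactness, there is $j_0$ such that each unit covector $\pi_0\in P$ has $|\pi_j|>C_0+1$ for some $j\in[0,j_0]$. By (\ref{eq.convex}) with $a=0$,
\begin{equation}\label{eq.grow}
|\pi_0|\leq C_0\lambda^{b-j_0}|\pi_b|\quad\text{for }\pi_0\in P,\ b\geq j_0.
\end{equation}
Fix $l$ with $C_0^2\lambda^{2l}\leq1/4$. Take a covector orbit with $|\zeta_b|=1$ and $\zeta_b(v_b)=|v_b|$, and split it as $\zeta=\sigma+\pi$, where $\sigma_0\in S^+$ and $\pi_0\in P$. By (\ref{eq.decay}) and (\ref{eq.convex}),
$$|\pi_{b+l}|\leq A^l+C_0\lambda^l(1+|\pi_b|),\qquad|\pi_b|\leq C_0\lambda^b|\pi_0|+C_0\lambda^l|\pi_{b+l}|.$$
For large $b$, (\ref{eq.grow}) gives $C_0\lambda^b|\pi_0|\leq|\pi_b|/4$. So the two inequalities bound $|\pi_b|$ independently of $b$. By (\ref{eq.grow}) again, $|v_b|=\pi_0(v_0)\to0$, as claimed.

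Similarly, the vectors that annihilate $S^-$ tend to $0$ as $j\to-\infty$. Since $S^+\cap S^-=0$, the two annihilators span $T_{x_0}M$.

For $N\geq m$, apply this to the periodic word $w^N\in\mathcal S_m$ that has the letter $f$ exactly at the multiples of $N+1$. Its orbits satisfy $x_{j(N+1)}=f_N^j(x_0)$. By Theorem \ref{th.Mane}, $f_N$ satisfies Axiom A and strong transversality.
\smallskip

{\bf (3)} \emph{The non-wandering set.} By an {\sf $N$-orbit} we mean an orbit of $w^N$ with $x_0\in\Omega(f_N)$, or a shift of such an orbit, taken together with its word. By a {\sf limit orbit} we mean a termwise limit of $N_i$-orbits, where $N_i\to\infty$. Its word lies in $\mathcal S_\infty$.

Since $\Omega(f_N)$ is hyperbolic, $T^\ast_{x_0}M=S^+\oplus S^-$ along an $N$-orbit. The estimates (\ref{eq.decay}) are uniform in $N$. So, along a limit orbit, we get two subspaces of complementary dimensions that consist of covectors decaying forward and backward, respectively. By step (1), they intersect trivially, and thus span $T^\ast_{x_0}M$. Hence \emph{along a limit orbit, every bounded vector orbit is zero}. This has two consequences.

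First, a limit orbit comes from a point of $W^u(p)\cap W^s(q)$ or of $f(W^u(p))\cap W^s(q)$ at which the two tangent spaces intersect trivially. Such intersections are isolated in $W^u(p)\times W^s(q)$, so there are countably many of them. Thus the set $Q$ of the points $x_0$ of all limit orbits is countable. It is also compact, being the upper limit of a sequence of subsets of $M$.

Second, there is $r>0$ such that, for all large $N$, two $N$-orbits with the same word coincide if they stay within the distance $r$ from each other. Otherwise, there would be pairs of distinct $N_i$-orbits, $N_i\to\infty$, whose mutual distances have suprema $d_i\to0$. Shift each pair so that the distance at $j=0$ is at least $d_i/2$. Dividing the difference of the two orbits by $d_i$ in the exponential charts and passing to a subsequence, we would get a bounded non-zero vector orbit along a limit orbit.

The compact countable set $Q$ is covered by finitely many disjoint open sets of diameters less than $r$. For large $N$, all the points of all $N$-orbits lie in their union. If $\Gamma\subset\Omega(f_N)$ is connected, then each of its images along the word $w^N$ lies in one of these open sets. By the choice of $r$, $\Gamma$ has at most one point.
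\end{proof}

We can now prove the main result.

\begin{theorem}[The Contact Density Theorem]\label{th.main}
Let $f$ be a contactomorphism of a closed cooriented contact manifold $(M,\xi)$, and let $\e>0$. Then there is a path of contactomorphisms $\{f_{(t)}\}_{t\in[0,1]}$, starting at $f$, such that:
\begin{itemize}
\item $\operatorname{dist}\big(f_{(t)}(x),f(x)\big)<\e$ for all $x\in M$ and $t\in[0,1]$,
\item $f_{(1)}$ is a Smale diffeomorphism; in particular, it is structurally stable.
\end{itemize}
\end{theorem}

\begin{proof}
Let $X$ be the field from Theorem \ref{th.short} whose trajectories have diameters less than $\e/2$, and let $\phi_t$ be its flow.

Choose contact fields $X_1,\dots,X_l$ that span every tangent space of $M$. For $a\in\R^l$, let $\tau_a$ be the time-one map of $\sum_ia_iX_i$. Near $a=0$, the map $a\mapsto\tau_a(x)$ is a submersion for every $x$. By the parametric transversality theorem, for almost every small $a$, the manifold $\tau_af(W^u(p))$ is transversal to $W^s(q)$ for all zeros $p,q$ of $X$. Choose such an $a$ so small that the maps $\tau_{ta}$, $t\in[0,1]$, move points by less than $\e/2$.

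By Theorem \ref{th.fit}, $\phi_N\circ\tau_a\circ f$ is a Smale diffeomorphism for large $N$. It is joined to $f$ by the path $\tau_{ta}\circ f$, $t\in[0,1]$, followed by the path $\phi_t\circ\tau_a\circ f$, $t\in[0,N]$. Both paths consist of contactomorphisms. However large $N$ is, along the second one each point stays on a single trajectory of $X$, and thus moves by less than $\e/2$.
\end{proof}

\section{On applications of the Density Theorem to convex hypersurfaces and contact homeomorphisms}

Let $f$ be a contactomorphism that preserves the coorientation, so that $f^\ast\alpha=c_f\,\alpha$ with $c_f>0$. The contact structure $\ker(\alpha+r\,dt)$ on $M\times\R_t\times\R_r$ is invariant under the map
$$(x,t,r)\mapsto\big(f(x),\,t-1,\,c_f(x)\,r\big).$$
The hypersurface $\{r=0\}$ in the quotient is the {\sf suspension} of $f$. A hypersurface is {\sf convex} if some contact vector field is transversal to it. By \cite{Ch}, there are $C^1$-open sets of contactomorphisms whose suspensions are not convex. The next corollary shows that there are no such $C^0$-open sets.

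\begin{corollary}\label{cor.convex}
If $f$ preserves the coorientation, then the Smale contactomorphism $f_{(1)}$ in Theorem \ref{th.main} can be chosen so that its suspension is convex.
\end{corollary}

\begin{proof}
We keep the notations from the proof of Theorem \ref{th.main} and rename $\tau_a\circ f$ as $f$. Let $Y$ be as in Theorem \ref{th.short}, and define $\mu$ by $\mathcal L_X\alpha=\mu\alpha$. At a zero of $X$, we have $-\mu\,\alpha(Y)=\alpha([X,Y])>0$.

If $\mu(p)<0$, then $W^u(p)$ is isotropic. Indeed, for $v\in TW^u(p)$, the vector $D\phi_t(v)$ tends to $0$ as $t\to-\infty$, while $\alpha(D\phi_t(v))=e^{\int_0^t\mu}\alpha(v)$ is unbounded unless $\alpha(v)=0$. So $\dim W^u(p)\leq n$. Similarly, $\dim W^s(q)\leq n$ if $\mu(q)>0$. By transversality, $f(W^u(p))$ and $W^s(q)$ are disjoint whenever $\mu(p)<0<\mu(q)$.

Put $Y_t:=\phi_t^\ast Y$. The function
$$\alpha(Y_t)(x)=e^{-\int_0^t\mu(\phi_{t'}(x))\,dt'}\,\alpha(Y)(\phi_t(x))$$
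increases with $t$, since $\frac{d}{dt}Y_t=\phi_t^\ast[X,Y]$. It tends to $+\infty$ as $t\to+\infty$ if $x\in W^s(q)$ with $\mu(q)<0$. It tends to $-\infty$ as $t\to-\infty$ if $x\in W^u(p)$ with $\mu(p)>0$. By the previous paragraph, for each $x$, the first case applies to $f(x)$ or the second case applies to $x$. So $\alpha(f^\ast Y_t-Y_{-t})$ increases to $+\infty$ at each point. By compactness, it is positive everywhere for large $t$.

Thus, for large $N$, the contact field $U:=Y_{-N/2}$ and the map $f_N=\phi_N\circ f$ satisfy $\alpha(f_N^\ast U-U)>0$. Put $U^j:=(f_N^j)^\ast U$. Choose a smooth function $\sigma$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[2,\infty)$, with $\sigma'>0$ on $(0,2)$. The contact fields
$$U_t:=\sum_{j\in\Z}\big(\sigma(t-j+1)-\sigma(t-j)\big)\,U^j$$
satisfy $U_{t+1}=f_N^\ast U_t$. So the contact field with the Hamiltonian $K(x,t):=\alpha(U_t)(x)$ with respect to $\alpha+r\,dt$ descends to the quotient. By (\ref{eq.ham}), its $\partial_r$-component along $\{r=0\}$ equals $-\partial_tK$. Since
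$$\partial_tK=\sum_j\sigma'(t-j)\,\alpha(U^{j+1}-U^j)>0,$$
this field is transversal to the suspension of $f_N$.
\end{proof}

Let $\mathcal H$ be the closure of the contactomorphism group in the group of homeomorphisms of $M$ with the $C^0$-topology. It is a Baire space, whose elements are called {\sf contact homeomorphisms}. Recall that a homeomorphism $g$ has the {\sf shadowing property} if, for each $\e>0$, there is $\delta>0$ such that every sequence $\{x_j\}_{j\in\Z}$ with $\operatorname{dist}(g(x_j),x_{j+1})<\delta$ stays $\e$-close to some orbit of $g$.

\begin{corollary}\label{cor.generic}
A generic element of $\mathcal H$ has a totally disconnected chain recurrent set and has the shadowing property.
\end{corollary}

\begin{proof}
We follow the argument of Odani \cite{O} for homeomorphisms. By Theorem \ref{th.main}, Smale contactomorphisms are dense in $\mathcal H$. Let $f$ be one of them, and let $\e>0$ be small.

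The chain recurrent set of $f$ is $\Omega(f)$. So it is covered by finitely many disjoint open sets of diameters less than $\e$. By the upper semi-continuity of chain recurrent sets, the same is true for all $g$ near $f$.

Next, $f$ has the shadowing property (see \cite{Pi}) and is topologically stable \cite{N}. So each $g$ near $f$ admits a continuous map $\pi:M\to M$, $\e$-close to the identity and hence surjective, with $\pi\circ g=f\circ\pi$. If $g$ is close enough to $f$, a sufficiently fine pseudo-orbit of $g$ stays $\e$-close to the $f$-orbit of some point $y$. Then it stays $2\e$-close to the $g$-orbit of any point of $\pi^{-1}(y)$.

Thus, for each small $\e$, both approximate properties hold on an open dense subset of $\mathcal H$. The intersection of these subsets over a sequence $\e\to0$ is the required residual set.
\end{proof}

\end{document}
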